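\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{qtns}[thm]{Questions}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\Gam}{\Gamma}
\newcommand{\Lam}{\Lambda}
\newcommand{\lam}{\lambda}
\newcommand{\bs}{\backslash}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}
\newcommand{\prf}{\smallskip\noindent\textbf{Proof.} }
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
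\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Or}{O}

\title[Royden's theorem for divisor complements]{Royden's theorem for moduli of K3 surfaces and other divisor complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all biholomorphic automorphisms of the universal cover of the moduli space of polarized K3 surfaces, in every degree. They are generated by deck transformations and Fourier--Mukai dualities. For smooth plane quartics and smooth cubic surfaces, threefolds and fourfolds we show that there are only deck transformations. These results follow from two general rigidity theorems for complements of totally geodesic divisors, one for ball quotients and one for orthogonal modular varieties.
\end{abstract}

\maketitle

\section{Introduction}

Let $\calK_{2d}$ be the moduli space of complex K3 surfaces with a primitive ample class of degree $2d$. We view moduli spaces as effective complex orbifolds, and write $\wt M$ for the universal cover of an orbifold $M$. Royden \cite{Royden} proved that in genus at least two every biholomorphism of Teichm\"uller space is a mapping class. Our first two results extend his theorem to other moduli spaces.

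\begin{thm}\label{thm:K3}
The group $\pi_1(\calK_{2d})$ is normal in $\Aut(\wt\calK_{2d})$. The quotient is trivial if $d=1$. If $d>1$ it is $(\bbZ/2\bbZ)^{\omega(d)-1}$, where $\omega(d)$ is the number of primes dividing $d$.
\end{thm}

The extra automorphisms come from isometries of the primitive cohomology lattice. They send a very general K3 surface to its Fourier--Mukai partners \cite{Oguiso}.

\begin{thm}\label{thm:hyp}
Let $M$ be the moduli space of smooth plane quartics, cubic surfaces, cubic threefolds or cubic fourfolds. Then $\Aut(\wt M)=\pi_1(M)$. Hence every biholomorphism between connected covering spaces of $M$ commutes with the projections to $M$.
\end{thm}

The closest earlier result is due to Baldi--Farb--Javanpeykar--Stover \cite{BFJS}, who proved that $\Aut(M)=1$ for cubic surfaces. They asked what happens for other divisor complements in locally symmetric varieties, naming plane quartics, and they announced a classification of the automorphisms of such complements in type IV. Ding--Si--Sun \cite{DSS} asked whether $\Aut(M)=1$ for cubic threefolds. The proof in \cite{BFJS} rests on braid relations among generators of $\pi_1(M)$. These relations are lost in finite index subgroups, and an automorphism of $\wt M$ is not known in advance even to commensurate $\pi_1(M)$. We use a different method.

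Here is the general setting. Let $\bbD$ be a complex ball or a bounded symmetric domain of type IV, of dimension $n$. Let $\Gam<\Aut(\bbD)$ be an arithmetic lattice, and let $D$ be a nonempty totally geodesic divisor in $X=\Gam\bs\bbD$, possibly reducible and with arbitrary self-intersections. Its preimage in $\bbD$ is an arrangement $\calH$ of hyperplane sections, called \emph{mirrors}. Put $M=X\ssm D$ and $K=\pi_1(\bbD\ssm\calH)$, and let $\wh\Gam$ be the stabilizer of $\calH$ in $\Aut(\bbD)$. We call $M$ \emph{rigid} if every automorphism of $\wt M$ covers an element of $\wh\Gam$. In that case there is an exact sequence
\[
1\longrightarrow K\longrightarrow\Aut(\wt M)\longrightarrow\wh\Gam\longrightarrow 1 .
\]

For balls, rigidity can fail only if an explicit linear system has a nonzero solution. Let $\lam$ be the Hodge line bundle, let $X_H$ be the quotient of a mirror $H$ by its stabilizer, and let $\theta_{HH'}$ be the angle between two mirrors that meet.

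\begin{thm}\label{thm:ball}
Let $\bbD$ be a ball of dimension $n\ge4$. If $M$ is not rigid, then there is a nonzero $\Gam$-invariant function $\delta:\calH\to\bbC$ such that, for every mirror $H$,
\begin{equation}\label{eq:ball}
n\,\delta_H\,\lam=\sum_{H'\ne H}\delta_{H'}\big((n+1)\cos^2\theta_{HH'}-1\big)[H\cap H']\quad\text{in }H^2(X_H;\bbC).
\end{equation}
\end{thm}

A \emph{flat} is a nonempty intersection $L$ of mirrors. The remaining mirrors cut out a divisor complement $M_L$ in the quotient of $L$. Logarithmic projective connections are defined in Section~\ref{ssec:conn}.

\begin{thm}\label{thm:IV}
Let $\bbD$ be of type IV and dimension $n\ge5$. Suppose that $H^1(M;\bbQ)=0$, and that $M_L$ has no logarithmic projective connection for any flat $L$ of codimension one or two. Then $M$ is rigid.
\end{thm}

The second hypothesis can also be tested by a linear system, namely \eqref{eq:IV} below. Proposition~\ref{prop:lattice} verifies it for a large class of lattices.

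\begin{rem}
Some hypothesis is necessary. The Deligne--Mostow weights $(1,1,1,1,1,1,2)/4$ make $\mathcal M_{0,7}$ a divisor complement in a quotient of the $4$-ball \cite{DM}. The group $S_7$ mixes meridians whose images in $\Gam$ have orders $2$ and $4$, so this complement is not rigid.
\end{rem}

The proofs have three ingredients. First, $\pi_1(M)$ has finite index in $\Aut(\wt M)$. Here we follow the Lie-theoretic outline of Farb--Weinberger \cite{FW}, with a Liouville argument in place of their compactness and asphericity. Second, the logarithmic cotangent bundle of a suitable compactification is intrinsic to $M$, so projective connections can be averaged over $\Aut(\wt M)$. Third, in type IV an identity for the second Chern character shows that $\lam$ is intrinsic. Equation \eqref{eq:ball} is a relative of Hirzebruch's proportionality equations \cite{BHH} and of the Dunkl condition of Couwenberg--Heckman--Looijenga \cite{CHL}; see also \cite{dBP}.

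\medskip
\noindent\textbf{Further questions.} Our results concern biholomorphisms. They do not address the questions in \cite{BFJS} about abstract automorphisms of $\pi_1(M)$.

\begin{qtns}{\ }
\begin{enumerate}
\item Is every divisor complement as above rigid once $n$ is large enough?
\item Does Theorem~\ref{thm:hyp} hold for smooth hypersurfaces of higher degree and dimension?
\end{enumerate}
\end{qtns}

\subsubsection*{Organization of the paper}
Section~\ref{sec:prelim} sets up compactifications, Section~\ref{sec:discrete} proves finiteness of the index, and Section~\ref{sec:res} computes residues of projective connections. Theorems~\ref{thm:ball} and~\ref{thm:IV} are proved in Sections~\ref{sec:ball} and~\ref{sec:IV}. Section~\ref{sec:app} applies them to moduli spaces.

\section{Divisor complements and their compactifications}\label{sec:prelim}

\subsection{Mirrors and flats}

We have $\bbD\subset\bbP(V)$, where $V$ carries a hermitian form of signature $(1,n)$ or is the complexification of a real quadratic space of signature $(2,n)$. Mirrors have the form $v^\perp$ with $v$ negative. The tautological bundle $\lam$ is ample on the Baily--Borel compactification $X^*$, and the normal bundle of a mirror is $\lam^{-1}$. A flat $L$ is a domain of the same kind as $\bbD$, with arithmetic quotient $X_L$.

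Call $\Gam$ \emph{small} if it is neat and distinct mirrors in the same $\Gam$-orbit are disjoint. Deep congruence subgroups are small. Statements about orbifolds are understood equivariantly on the cover given by a small normal subgroup.

We use three standard facts. In all three, $n\ge2$ for balls and $n\ge3$ in type IV.
\begin{enumerate}
\item[(F1)] The bundles $T_X$ and $T_X\otimes\lam$ have no nonzero sections, and every endomorphism of $T_X$ is scalar. Indeed, $X^*\ssm X$ has codimension at least two, and $T_X$ is $\lam$-stable because the invariant metric is K\"ahler--Einstein with irreducible holonomy.
\item[(F2)] If $X^*\ssm X$ has codimension at least three, then a general complete intersection surface $S\subset X^*$ lies in $X$, and $H^2(X;\bbC)\to H^2(S;\bbC)$ is injective \cite{GM}.
\item[(F3)] A dominant morphism from a product of two smooth varieties to $X$ is constant along one factor. Indeed, for small $\Gam$ the two fundamental groups have commuting images that generate a Zariski dense subgroup of a simple adjoint group. One image is therefore trivial, and that factor lifts to the bounded domain $\bbD$.
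\end{enumerate}

\subsection{A compactification}

Let $\Gam$ be small. Choose a smooth projective toroidal compactification $\ol X$ \cite{AMRT} whose cones meet the hyperplanes defined by the mirrors in faces; compare \cite{Loo}. Near any point, $\ol X$ has coordinates
\begin{equation}\label{eq:chart}
e^{2\pi iw_1},\dots,e^{2\pi iw_s},w_{s+1},\dots,w_n .
\end{equation}
At an interior point $s=0$ and the $w_j$ are Harish-Chandra coordinates centered there. At a boundary point they are affine coordinates on a Siegel domain. In both cases the mirrors through the point are defined by linear forms $\ell$ in $w_{s+1},\dots,w_n$.

Blow up the closures of the flats in order of increasing dimension, as in \cite{DCP}. This gives a normal crossing compactification $\ol M$ of $M$, and $\Omega^1_{\ol M}(\log)$ is locally generated by the forms $dw_j$ and $d\log\ell$. The boundary consists of the \emph{cusp divisors}, which come from $\ol X\ssm X$, and a divisor
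\[
E_L\cong\ol M_L\times\ol\Phi_L
\]
for each orbit of flats $L$. Here $\Phi_L$ is the complement of a hyperplane arrangement in the projectivized normal space of $L$. It is a point when $L$ is a mirror.

A morphism $f$ of normal crossing compactifications is \emph{log \'etale} if $f^*\Omega^1(\log)=\Omega^1(\log)$. Such a map is locally monomial. Thus every open boundary stratum of the source is a finite cover of a torus bundle over an open stratum of the target.

\begin{lem}\label{lem:common}
Let $f_1,\dots,f_k:Z\to M$ be finite holomorphic covering maps. Then $Z$ has a normal crossing compactification $Y$ on which all the $f_i$ extend to log \'etale morphisms $Y\to\ol M$.
\end{lem}

\begin{proof}
Give $Z$ the algebraic structure induced by $f_1$. All the $f_i$ are algebraic by \cite{Borel}.

Let $Y$ be any normal crossing compactification of $Z$. We claim that $f_i$ extends to a morphism to $\ol M$ after blowing up boundary strata of $Y$. It extends to $\ol X$ once each cone of local monodromy logarithms lies in a cone of the fan \cite[Ch.~III, \S7]{AMRT}, and this is achieved by subdivision. Each function $\ell\circ f_i$ then vanishes only on the boundary, so it is locally a monomial times a unit. The ideals of the flats therefore pull back to monomial ideals, which become principal after further blowups of strata. This proves the claim.

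Now take a toroidal resolution of the normalization of $\ol M$ in $Z$ with respect to $f_1$, and apply the claim to it. We obtain $Y$ on which $f_1$ is log \'etale and all the $f_i$ extend. Thus $f_i^*\Omega^1(\log)\subset f_1^*\Omega^1(\log)$. Exchanging $f_1$ and $f_i$ gives the opposite inclusion on another model. Pulling back to a common model shows that the inclusion on $Y$ is an equality.
\end{proof}

\subsection{Projective connections}\label{ssec:conn}

A \emph{projective connection} is given locally by a torsion-free holomorphic connection on the tangent bundle, up to adding tensors $\varphi\otimes\Id+\Id\otimes\varphi$ with $\varphi$ a $1$-form \cite{KO}. Projective connections form an affine space over the trace-free sections of $\mathrm{Sym}^2\Omega^1\otimes T$. We call one \emph{logarithmic} if near each point of the compactification it has a representative that maps $\Omega^1(\log)$ into $\Omega^1(\log)\otimes\Omega^1(\log)$.

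This condition holds if and only if it holds after pullback by a surjective log \'etale map. By Lemma~\ref{lem:common} it does not depend on the choice of $\ol M$, and it is preserved by all biholomorphisms between finite covers of $M$. By averaging, $M$ has a logarithmic projective connection if some finite cover does.

The flat connection $\nabla^w$ of the coordinates $w_j$ is logarithmic, since $\nabla^w dw_j=0$ and $\nabla^w d\log\ell=-d\log\ell\otimes d\log\ell$. This gives a global logarithmic projective connection in three cases.
\begin{enumerate}
\item[(a)] On $M$ when $\bbD$ is a ball. We call this connection \emph{standard}.
\item[(b)] On $E_L=\ol\Phi_L$ when $L$ is a point.
\item[(c)] On a cusp divisor in type IV. Such a divisor is given by an isotropic vector $e$ and a ray in $e^\perp/e$, which together span a plane $P\subset V$. If the divisor is $\{e^{2\pi iw_1}=0\}$, then $w_2,\dots,w_n$ are affine coordinates on $\bbP(V/P)$. Hence they change projectively from chart to chart.
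\end{enumerate}

\section{The automorphism group of $\wt M$ is discrete}\label{sec:discrete}

Write $A=\Aut(\wt M)$ and $\pi=\pi_1(M)$. Let $p:\wt M\to\bbD$ and $\rho:\pi\to\Gam$ be the natural maps.

\begin{prop}\label{prop:discrete}
If $n\ge3$, then $\pi$ has finite index in $A$.
\end{prop}

We may assume that $\Gam$ is small. Since $\wt M$ is Kobayashi hyperbolic, $A$ is a Lie group acting properly \cite{Kob}. The Kobayashi--Eisenman measure is nonzero and $A$-invariant. It has finite mass on $M$, by the Schwarz lemma on punctured polydiscs. Hence $\pi$ is a lattice in $A$, and $\pi\cap A^0$ is a lattice in the identity component $A^0$. It suffices to show that $A^0=1$.

\step{1} Let $B\le A^0$ be closed, connected and normalized by a finite index subgroup $\pi'$ of $\pi$. If $B\cap\pi$ is a lattice in $B$ and lies in $K$, then $B=1$.

\prf Let $d$ be the distance of curvature $-1$ on the unit disc, and put $G=\tanh^2(d/4)$. This function on the bidisc is strictly plurisubharmonic off the diagonal. By invariance it is enough to check this at $(-a,a)$ with $0<a<1$, where by symmetry the Levi form is diagonal in the directions $(-1,1)$ and $(1,1)$. In the first direction $G(-\zeta,\zeta)=|\zeta|^2$. In the second, the value of $\tanh^2(d/2)$ at $(-a+\zeta,a+\zeta)$ is
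\[
\frac{4a^2}{(1+a^2-|\zeta|^2)^2+4a^2(\operatorname{Im}\zeta)^2},
\]
which has a critical point with positive Laplacian at $\zeta=0$.

Let $c(x,y)$ be the maximum of $G(f(x),f(y))$ over holomorphic maps $f$ from $\bbD$ to the disc. It is bounded, continuous, plurisubharmonic and $\Aut(\bbD)$-invariant on $\bbD\times\bbD$. The function
\[
x\longmapsto\iint_{((B\cap\pi)\bs B)^2}c\big(p(bx),p(b'x)\big)\,db\,db'
\]
descends to a bounded plurisubharmonic function on the quasiprojective variety $\pi'\bs\wt M$, so it is constant. Every integrand is therefore pluriharmonic, including $u(x)=c(p(bx),p(x))$.

Suppose that $u(x_0)>0$, and let $f$ attain the maximum at $x_0$. The maximum principle gives $G(f\circ p\circ b,f\circ p)=u$. Strict plurisubharmonicity of $G$ then forces $f\circ p$ to be constant, which is false. So $p\circ b=p$ for all $b\in B$. As $p$ is a local biholomorphism and $B$ is connected, $B=1$.

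\step{2} If $A^0\ne1$, then $A^0$ has a closed connected semisimple normal subgroup $B$ without compact factors, normalized by a finite index subgroup $\pi'$ of $\pi$, such that $\Delta=B\cap\pi'$ is an irreducible lattice in $B$ and $\rho(\Delta)$ is Zariski dense.

\prf Let $R$ be the largest connected normal amenable subgroup of $A^0$. Then $R\cap\pi$ is a lattice in $R$; see \cite{Geng}. Its image in $\Gam$ is normal and amenable, hence trivial. By Step 1, $R=1$, so $A^0$ is semisimple without compact factors. Decompose $\pi\cap A^0$ virtually into irreducible lattices \cite[Ch.~V]{Rag}, and let $B$ be one of the corresponding factors. By Step 1, $\rho(\Delta)$ is nontrivial. It is normal in $\rho(\pi')$, so it is Zariski dense.

\step{3} There is no such $B$.

\prf Let $\Ad$ denote the action of $\pi'$ on the Lie algebra of $B$. The group $\Ad(\pi')$ normalizes the lattice $\Ad(\Delta)$, so it contains it with finite index. The kernel of $\Ad$ centralizes $\Delta$, so it lies in $K$. Thus $\rho|_{\pi'}$ factors through $\Ad(\pi')$.

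Let $t\in K\cap\pi'$ be a positive power of a meridian around a mirror $H$. The group $H_1(K;\bbZ)$ is free on the set of mirrors, and $\pi$ permutes this basis through $\Gam$. So the centralizer of any positive power of $t$ maps into the stabilizer of $H$, and cannot contain $\Delta$. Hence $\Ad(t)$ has infinite order.

It follows that $\Ad(K\cap\pi')$ is an infinite normal subgroup of infinite index in $\Ad(\pi')$. By the normal subgroup theorem \cite{Margulis}, $B$ has real rank one. The centralizer of $\Ad(t)$ in $\Ad(\pi')$ is then virtually nilpotent. But $t$ is central in the fundamental group of a punctured tubular neighborhood of $M_H$. Its centralizer in $\pi'$ therefore maps onto a lattice in $\Aut(H)$, which is not virtually nilpotent. This contradiction proves Proposition~\ref{prop:discrete}. \qed

\section{Residues of logarithmic projective connections}\label{sec:res}

Let $z$ be a local equation of a mirror $H$. Let $\nu$ be a holomorphic vector field with $dz(\nu)=1$ that is orthogonal to $H$ along $H$. Put
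\[
S_H=\frac{dz\otimes dz}{z}\otimes\nu .
\]
The polar part of $S_H$ does not depend on these choices.

\begin{prop}\label{prop:res}
Let $n\ge4$ for balls and $n\ge5$ in type IV, and let $\nabla$ be a logarithmic projective connection on $M$. There is a $\Gam$-invariant function $\delta:\calH\to\bbC$ such that $\nabla-\sum\delta_HS_H$ is, locally on $\bbD$, a holomorphic projective connection. For balls $\delta$ satisfies \eqref{eq:ball}. In type IV it satisfies
\begin{equation}\label{eq:IV}
(\delta_H-1)\,\lam=\sum_{H'\ne H}\delta_{H'}\cos^2\theta_{HH'}\,[H\cap H']\quad\text{in }H^2(X_H;\bbC).
\end{equation}
\end{prop}

\step{1} The polar part of $\nabla$ along $H$ is $\delta_HS_H$ for a constant $\delta_H$.

\prf In each chart \eqref{eq:chart}, the trace-free difference $\Theta=\nabla-\nabla^w$ is a logarithmic tensor. A change of chart alters $\Theta$ by a tensor without poles along the mirrors, so the polar terms considered below are globally defined.

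Let $L$ be a flat of codimension at most two. Call a logarithmic tangent vector along $E_L$ \emph{vertical} if it maps to zero in $T_{\ol M_L}(-\log)$. On a slice $\ol M_L\times\{\mathrm{pt}\}$ the vertical bundle is an extension of trivial bundles, while $T_{\ol M_L}(-\log)$ has no sections by (F1). Therefore:
\begin{equation}\label{eq:vert}
\text{along $E_L$, the tensor $\Theta$ sends two vertical vectors to a vertical vector.}
\end{equation}

Write $\epsilon=z\partial_z$. For $L=H$, \eqref{eq:vert} says that $\Theta$ has at most a simple pole along $H$. It also shows that $\xi\mapsto\Theta(\epsilon,\xi)$ induces an endomorphism $\beta$ of $T_{\ol M_H}(-\log)$.

Now let $L=\{z=z'=0\}$ be a flat of codimension two in $H$. Near $E_H\cap E_L$ we have $z=uz'$, with $E_H=\{u=0\}$ and $E_L=\{z'=0\}$. By \eqref{eq:vert}, the components of $\beta(z'\partial_{z'})$ are divisible by $z'$. So $\beta$ is a holomorphic endomorphism of $T_H$, and it is a constant by (F1). The polar part of $\Theta$ along $H$ is thus
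\[
\frac{dz\otimes dz}{z}\otimes\eta+\beta\Big(\frac{dz}{z}\otimes\Id+\Id\otimes\frac{dz}{z}\Big),
\]
where $dz\otimes\eta$ is a meromorphic section of $\mathrm{Hom}(N_H,T_\bbD|_H)$. The second term is projectively trivial.

By \eqref{eq:vert} again, the components of $\Theta(\epsilon,\epsilon)=uz'(\eta+2\beta\partial_z)+O(u^2)$ in a frame of $T_\bbD$ are divisible by $z'$. Hence $\eta$ has no pole along $L$. Finally $\mathrm{Hom}(N_H,T_\bbD|_H)=\mathcal O\oplus(T_H\otimes\lam)$, so (F1) gives $\eta=\delta_H\nu$ with $\delta_H$ constant. Hartogs' theorem now gives the first assertion of the proposition.

\medskip
For the equations we use the following observation. Suppose that each local frame $x$ of $\lam$ determines a $1$-form $a_x$ on $H$, equivariantly, with logarithmic poles and constant residues. Suppose that $a_{fx}=a_x-c\,d\log f$ for a constant $c$. Then the residue divisor has class $c\lam$ in $H^1(\Omega^1)$, and so in $H^2(X_H;\bbC)$ by (F2). Below we take $z=(x,v)$, where $H=v^\perp$. Replacing $x$ by $fx$ replaces $z$ by $fz$. We write $\varphi=d\log f$.

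\step{2} For balls, $\delta$ satisfies \eqref{eq:ball}.

\prf Here $\Theta$ is globally defined. The trace-free part of $S_H$ is
\[
S_H^0=S_H-\frac1{n+1}\Big(\frac{dz}{z}\otimes\Id+\Id\otimes\frac{dz}{z}\Big).
\]
For $\xi\in T_H$ put $a_x(\xi)=dz\big((\Theta-\delta_HS^0_H)(\nu,\xi)\big)$. Replacing $z$ by $fz$ changes $S_H$, along $H$, by $(dz\otimes\varphi+\varphi\otimes dz)\otimes\nu$ plus a multiple of $dz\otimes dz$. Therefore $a_{fx}=a_x-\frac n{n+1}\delta_H\varphi$. The term $\delta_{H'}S^0_{H'}$ of $\Theta$ contributes the residue $\delta_{H'}\big(\cos^2\theta_{HH'}-\frac1{n+1}\big)$ along $H\cap H'$. The observation gives \eqref{eq:ball}.

\step{3} In type IV, $\delta$ satisfies \eqref{eq:IV}.

\prf The frame $x$ defines a nondegenerate holomorphic quadratic form $q=(dx,dx)$ on $T_\bbD$. Let $\nabla^x$ be its Levi-Civita connection, and take $\nu=dz^\sharp/q(dz^\sharp,dz^\sharp)$. Put
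\[
a_x(\xi)=\frac{q\big((\nabla-\nabla^x-\delta_HS_H)(\nu,\nu),\,\xi\big)}{q(\nu,\nu)},\qquad\xi\in T_H .
\]
Projectively trivial tensors do not contribute, since $\nu$ is orthogonal to $\xi$. Now replace $x$ by $fx$. Up to such tensors, $\nabla^x$ changes by $-q\otimes\varphi^\sharp$. Along $H$, the value of $S_H$ on $(\nu,\nu)$ changes by $q(\nu,\nu)\varphi^\sharp$ plus a multiple of $\nu$. Therefore $a_{fx}=a_x-(\delta_H-1)\varphi$. The term $\delta_{H'}S_{H'}$ contributes the residue $\delta_{H'}\cos^2\theta_{HH'}$. This gives \eqref{eq:IV} and completes the proof of Proposition~\ref{prop:res}. \qed

\section{The proof of Theorem~\ref{thm:ball}}\label{sec:ball}

Suppose that \eqref{eq:ball} has only the zero solution.

\step{1} The standard connection is the only logarithmic projective connection on $M$.

\prf By Proposition~\ref{prop:res}, any other differs from it by a trace-free tensor $\Theta=(\Theta^k_{ij})$ that is holomorphic on $X$ and logarithmic at the cusps. We show that $\Theta=0$ by a Bochner argument; compare \cite{MY}. At a cusp put $y=\operatorname{Im}w_1$. Then $|\Theta|=O(y^{3/2})$ and the volume form is $O(y^{-n-1}dy)$. Since $n\ge4$, $\Theta$ is square integrable, and completeness of the metric justifies integration by parts.

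Let $\nabla$ now denote the Chern connection of the suitably scaled invariant metric. In a unitary frame, the curvature formula for the ball gives
\[
-\nabla_{\bar m}\nabla_l\Theta^k_{ij}=g_{l\bar m}\Theta^k_{ij}+g_{i\bar m}\Theta^k_{lj}+g_{j\bar m}\Theta^k_{il}-g_{l\bar k}\Theta^m_{ij}.
\]
Contract $m$ with $l$, and separately $m$ with $i$. Integrating by parts gives
\[
\int|\nabla_l\Theta^k_{ij}|^2=(n+1)\int|\Theta|^2,\qquad
\int\nabla_l\Theta^k_{ij}\,\ol{\nabla_i\Theta^k_{lj}}=(n+2)\int|\Theta|^2 .
\]
By Cauchy--Schwarz the second integral is at most the first, so $\Theta=0$.

\medskip
\noindent\textbf{Finishing the proof.} By Proposition~\ref{prop:discrete}, the standard connection on $\wt M$ has finitely many $A$-translates. They descend to a common finite cover of $M$, where they are logarithmic by Lemma~\ref{lem:common}. Their average is $A$-invariant and defines a logarithmic projective connection on $M$. By Step 1 it is the standard one. So every $g\in A$ preserves the standard connection, and $p\circ g=\gamma\circ p$ for some $\gamma\in\mathrm{PGL}(V)$. Since $\gamma$ preserves $p(\wt M)=\bbD\ssm\calH$, it lies in $\wh\Gam$. \qed

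\section{The proof of Theorem~\ref{thm:IV}}\label{sec:IV}

Let $\Gam'$ be a small normal subgroup of finite index in $\Gam$, with quotients $M'\subset X'$. By Proposition~\ref{prop:discrete} there is a finite index normal subgroup $\pi_0$ of $A$ contained in $\rho^{-1}(\Gam')$. The finite group $Q=A/\pi_0$ acts on $Z=\pi_0\bs\wt M$. Fix $g\in Q$. Let $f_1:Z\to M'$ be the projection, let $f_2=f_1\circ g$, and take $Y$ as in Lemma~\ref{lem:common}. Put $\lam_i=f_i^*\lam$.

\step{1} A boundary divisor $u$ of $Y$ maps onto a mirror under $f_1$ if and only if it does so under $f_2$.

\prf Suppose that $f_1(u)=E_H$ for a mirror $H$. The open stratum $u^\circ$ is a finite cover of $M_H$, so it contains no torus. Hence $f_2(u)$ is a divisor of $\ol{M'}$, and $u^\circ$ is a finite cover of its open stratum.

If $f_2(u)$ were a cusp divisor, or $E_L$ with $L$ a point, then $u^\circ$ would have a logarithmic projective connection by Section~\ref{ssec:conn}. So would $M_H$, contrary to hypothesis. If $f_2(u)=E_L$ with $0<\dim L<n-1$, then a finite cover of $u^\circ$ would be a nontrivial product with a finite map onto $M_H$, contrary to (F3). So $f_2(u)$ comes from a mirror. The converse is symmetric.

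\medskip
We call these divisors $u$ the \emph{mirrors of $Z$}. The group $Q$ permutes them, as valuations. Let $Z_i$ be the normalization of $(X')^*$ in $Z$ with respect to $f_i$. Let $Z_i^\circ\subset Z_i$ be the part lying over $X'$ minus the flats of codimension at least three.

\step{2} The identity of $Z$ extends to an isomorphism $Z_1^\circ\cong Z_2^\circ$.

\prf By Step 1 we only need to consider a point $y\in Z_1^\circ$ over a flat $L$ of codimension two. The fiber of $Y$ over $y$ is a connected curve that meets some mirror $u$. Apply the proof of Step 1 to the two log \'etale maps $f_i|_u$, using the hypothesis on $M_L$. It shows that $f_2$ sends the point of intersection into a flat $L'$ of codimension two, and into no smaller flat.

Each component of the fiber moves in a boundary divisor $E$ over $L$. Its open part is either $\bbC^*$ or a hyperbolic curve covering $\Phi_L$. Components of the first kind are contracted in $(X')^*$ by $f_2$, because the strata of $(X')^*$ are hyperbolic. For one of the second kind we may assume, by induction along the fiber, that the image of $E$ under $f_2$ contains that of $L'$. It is not a mirror, by Step 1, so the two images are equal. Now $E^\circ$ is a finite cover of $M_L\times\Phi_L$, and $\dim L'=n-2\ge3$. By (F3), $f_2$ contracts the direction of $\Phi_L$.

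Thus $Z_1^\circ\to Z_2^\circ$ is a morphism, and by symmetry it is an isomorphism.

\medskip
Let $S\subset Z_1^\circ$ be the preimage under $f_1$ of a general complete intersection surface in $(X')^*$, cut out by multiples of $\lam$. We can use the same $S$ for all $g$. Let $\kappa_i(u)$ be the ramification index of $f_i$ along the mirror $u$, and put $U_i=\sum_u\kappa_i(u)\,u$.

\step{3} The divisors $U_1$ and $U_2$ are numerically equivalent on $S$.

\prf Remove from $X'$ the flats of codimension at least three. Then blow up the flats of codimension two that lie in at least three mirrors, and call the result $\sigma:W\to X'$. Its boundary has normal crossings. It consists of the strict transforms $H$ of the mirrors and the exceptional divisors $E$. Let $\calT=T_W(-\log)$.

The flat bundle $V$ has graded pieces $\lam$, $T_{X'}\otimes\lam$ and $\lam^{-1}$, so $\ch(T_{X'})=(n+2)e^{-\lam}-1-e^{-2\lam}$. The sheaf $\sigma^*T_{X'}/\calT$ has a filtration whose pieces are $(\lam^{-1})^{\oplus2}|_E$ and $\mathcal O_H(H)$. Hence
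\begin{equation}\label{eq:chern}
-c_1(\calT)=n\lam+\sum H+2\sum E,\qquad
2\ch_2(\calT)=(n-2)\lam^2+\sum(2E^2+4\lam E)-\sum H^2 .
\end{equation}
The normal bundle of $H$ in $W$ is $-\lam-\sum E$.

The flats that were blown up are exactly those for which $\Phi_L$ is hyperbolic. So the normalized pullback $\wt S\to S$ of $\sigma$ extracts exactly the hyperbolic components in Step 2, and it is the same surface for $f_1$ and $f_2$. It has quotient singularities, so intersection numbers on it are defined. The two pullbacks of $\calT$ to $\wt S$ agree, by Lemma~\ref{lem:common}. Let $F_i$ be the pullback of $\sum E$ by $f_i$, and let $C=-c_1(\calT)$. On $\wt S$ we have, for all $i,j$ and all mirrors $u$,
\begin{equation}\label{eq:rel}
C=n\lam_i+U_i+2F_i,\qquad\lam_i\cdot F_j=0,\qquad(\lam_i+F_i)\cdot u=-\kappa_i(u)\,u^2 .
\end{equation}
For the last equation, note that distinct mirrors $u$ over the same $H$ are disjoint. Substituting \eqref{eq:rel} into \eqref{eq:chern} gives
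\[
2\ch_2(\calT)=(n-2)\lam_i^2+2F_i^2+U_i\cdot(\lam_i+F_i)=C\cdot(\lam_i+F_i)-2\lam_i^2 .
\]
On the other hand, expanding $C$ by means of $f_2$ gives
\[
C\cdot(\lam_1+F_1)=n\,\lam_1\cdot\lam_2+2F_1\cdot F_2-\sum_u\kappa_1(u)\kappa_2(u)\,u^2 .
\]
The right side is symmetric in the indices $1$ and $2$, so it also equals $C\cdot(\lam_2+F_2)$. We conclude that $\lam_1^2=\lam_2^2$ on $S$.

Put $d_j=\lam_1^{n-j}\lam_2^j$, computed on $Y$. We have just shown that $d_0=d_2$. Also $d_0=d_n$, since $f_1$ and $f_2$ have the same degree. The $\lam_i$ are nef and big, so the sequence $d_j$ is log concave by the Khovanskii--Teissier inequalities. Hence it is constant. By the Hodge index theorem, $\lam_1$ and $\lam_2$ are numerically equivalent on $S$. Pushing the first equation of \eqref{eq:rel} forward to $S$ proves the claim.

\step{4} The function $\kappa=\kappa_1$ is $Q$-invariant.

\prf We have $\kappa_2(u)=\kappa(gu)$. Let $\bar\kappa$ be the average of $\kappa$ over $Q$. By Step 3, $\sum(\bar\kappa(u)-\kappa(u))\,u$ is numerically trivial on $S$. This divisor is the pullback of a $\Gam$-invariant $\bbQ$-divisor on $X'$ supported on the mirrors, whose class in $H^2(X';\bbQ)$ vanishes by (F2). By the Gysin sequence, its coefficients are the residues of a class in $H^1(M';\bbQ)^\Gam=H^1(M;\bbQ)=0$. So $\kappa=\bar\kappa$.

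\medskip
\noindent\textbf{Finishing the proof.} The inertia group in $Q$ of a mirror $u$ is cyclic. The corresponding meridian in $K$ generates its unique subgroup of order $\kappa(u)$. Since meridians generate $K$, Step 4 shows that the image of $K$ in $Q$ is normal. Thus $A$ acts on
\[
K\pi_0\bs\wt M=\Gam_0\bs(\bbD\ssm\calH),\qquad\Gam_0=\rho(\pi_0).
\]
By Step 1 each element of $A$ extends to a holomorphic self-map of $\Gam_0\bs\bbD$ defined outside a subset of codimension two. We now conclude as in \cite[\S5]{BFJS}. The map lifts to $\bbD$ minus a subset of codimension two, and the lift extends to a holomorphic self-map $\gamma$ of the bounded domain $\bbD$. The same holds for the inverse, so $\gamma\in\Aut(\bbD)$. It preserves $\calH$, and the given element of $A$ covers an element of $\Gam_0\gamma\subset\wh\Gam$. \qed

\section{The proofs of Theorems~\ref{thm:K3} and~\ref{thm:hyp}}\label{sec:app}

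The period maps identify all our moduli spaces with divisor complements. See \cite{Huy} for K3 surfaces, \cite{Kondo,ACT1,ACT2,Laza,LooCubic} for the hypersurfaces, and \cite{Zheng} for the comparison of their orbifold structures.

\subsection{A criterion for lattices}

Root lattices are taken negative definite, and $U$ is the hyperbolic plane. For an even lattice $\Lam$ of signature $(2,n)$, let $\wt\Or^+(\Lam)$ be the group of isometries that preserve $\bbD$ and act trivially on $\Lam^*/\Lam$.

\begin{prop}\label{prop:lattice}
Suppose that $\Lam^*/\Lam$ is generated by at most $n-15$ elements, and that $\Gam$ contains the image of $\wt\Or^+(\Lam)$. Suppose that $\calH$ is defined by vectors $v\in\Lam^*$ with $-2\le v^2<0$, among them all roots of $\Lam$. Then $M_L$ has no logarithmic projective connection for any flat $L$ of codimension one or two.
\end{prop}

\begin{proof}
Let $\Lam_L\subset\Lam$ be the primitive sublattice whose domain is $L$. It has rank at least $n$, and its discriminant group is generated by at most $n-13$ elements. By \cite[Cor.~1.13.5]{Nikulin}, an even indefinite lattice splits off $U$ if its rank exceeds this number of generators by at least $3$. It splits off $E_8$ if the excess is at least $9$ and the signature allows it. Hence
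\[
\Lam_L=\Pi\oplus N,\qquad\Lam=\Pi\oplus N',\qquad\Pi=U^2\oplus E_8,
\]
with $N$ and $N'$ nonzero and negative definite.

Suppose that $M_L$ has a logarithmic projective connection, and let $\delta$ be given by Proposition~\ref{prop:res}. The group $\Or^+(\Pi)$ is transitive on the roots of $\Pi$, so $\delta$ takes a single value $\delta_0$ on their mirrors. Fix a root $r\in E_8$ and consider \eqref{eq:IV} for the mirror $H=r^\perp$ of $L$. Only vectors $v$ with $(v,r)\ne0$ contribute. Write $v=a+b$ with $a\in\Pi$ and $b\in(N')^*$. If $a^2<0$, then the bound $v^2\ge-2$ forces $v$ to be a root of $\Pi$.

Take an isotropic plane $J\subset U^2$. The corresponding cusp divisor of $X_H$ has a general fiber $B$ isogenous to an elliptic curve tensored with $E_7\oplus N$. Equation \eqref{eq:IV} holds on $\ol X_H$ modulo cusp divisors, and we restrict it to $B$, where divisor classes give quadratic forms on $E_7\oplus N$. The class $\lam$ gives zero, and the cusp divisor gives a nonzero multiple of the lattice form. A mirror contributes only if $v\in J^\perp$, and then it gives a positive multiple of $(\,\cdot\,,v)^2$. For such $v$ we have $a^2<0$, so $v$ is a root of $\Pi$. Thus $\delta_0$ times a nonzero form supported on $E_7$ is a multiple of the form of $E_7\oplus N$. Since $N\ne0$, we get $\delta_0=0$.

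Now restrict \eqref{eq:IV} to the subdomain of $H$ defined by $U^2\oplus E_7$. If $v^\perp$ meets this subdomain and $(v,r)\ne0$, then again $a^2<0$. So the right side vanishes, while the left side is $-\lam\ne0$. This is a contradiction.
\end{proof}

\subsection{K3 surfaces}

Here $\Lam=U^2\oplus E_8^2\oplus\langle-2d\rangle$, the group $\Gam$ is the image of $\wt\Or^+(\Lam)$, and $\calH$ consists of the mirrors of all roots. Proposition~\ref{prop:lattice} applies.

We check that $H^1(M;\bbQ)=0$. Since $\Gam$ has property (T), it suffices to show that the components of $D$ have independent classes. By Eichler's criterion there are at most two components: $D_1$, given by the roots with $r/2\notin\Lam^*$, and $D_2$, given by those with $r/2\in\Lam^*$. Distinct mirrors of the second kind are disjoint. Otherwise their roots $r,r'$ would be orthogonal, and $(r-r')/2$ would be a vector of $\Lam$ of norm $-1$. In a nontrivial relation $aD_1=bD_2$ we may take $a,b>0$. Restricting it to a mirror of the second kind would make $-b\lam$ effective, which is impossible.

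By Theorem~\ref{thm:IV}, $M$ is rigid. An element of $\wh\Gam$ permutes the roots, which span $\Lam$. So $\wh\Gam=\Or^+(\Lam)/\pm1$. The group $\Or^+(\Lam)$ surjects onto $\Or(\Lam^*/\Lam)\cong(\bbZ/2\bbZ)^{\omega(d)}$ \cite{Nikulin}, and $-1$ has nontrivial image exactly when $d>1$. This proves Theorem~\ref{thm:K3}. \qed

\subsection{Cubic fourfolds}

Here $\Lam=U^2\oplus E_8^2\oplus A_2$ and $\Gam=\Or^+(\Lam)/\pm1$. The mirrors are defined by the roots and by the vectors $v\in\Lam^*$ with $v^2=-2/3$. The discriminant hypersurface is irreducible, so $H^1(M;\bbQ)=0$. By Proposition~\ref{prop:lattice} and Theorem~\ref{thm:IV}, $M$ is rigid.

The lattice $\Lam$ is spanned by vanishing cycles. These are roots, they are connected to one another by chains with inner products $\pm1$, and they include an orthogonal pair. An element of $\wh\Gam$ sends each of them to a root or to a vector $\sqrt3\,v$. Inner products between the two kinds lie in $\sqrt3\,\bbZ$, so all the images are of one kind. No two vectors of the second kind are orthogonal, since $(v,v')\equiv\pm2/3$ modulo $\bbZ$. So all the images are roots, and $\wh\Gam=\Gam$.

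\subsection{Cubic surfaces}

The mirrors form a single orbit and meet orthogonally \cite{ACT1}. Equation \eqref{eq:ball} becomes $\delta\big(4\lam+\sum[H\cap H']\big)=0$, so $\delta=0$ and $M$ is rigid. By Proposition~\ref{prop:discrete}, $\Gam$ has finite index in $\wh\Gam$. It is a maximal lattice \cite[\S2.4]{BFJS}, so $\wh\Gam=\Gam$.

\subsection{Plane quartics and cubic threefolds}

In each case $\Gam$ is the projective isometry group of a hermitian lattice $\Lam$, over the Gaussian or the Eisenstein integers, and $\calH$ consists of the mirrors of all roots \cite{Kondo,HR,ACT2}. There are two orbits of mirrors. The first is nodal, and the second is hyperelliptic or chordal. The quotient of the complement of the second orbit is the moduli space of stable hypersurfaces.

Let $N$ be the degree of the discriminant and $m$ the order of the nodal reflections. At a hypersurface with one $A_2$ singularity, the local monodromy group $G$ is generated by two such reflections satisfying the braid relation. Let $h$ be its number of mirrors.
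\[
\begin{array}{l|cccccc}
&n&N&m&G&\text{degrees of }G&h\\\hline
\text{plane quartics}&6&27&4&G_8&8,\,12&6\\
\text{cubic threefolds}&10&80&3&G_4&4,\,6&4
\end{array}
\]

Let $\delta$ be a solution of \eqref{eq:ball}. A general plane section of the discriminant is a curve of degree $N$, with $a$ nodes and $b$ cusps, say. A finite cover of its normalization maps to $X_H$ for a nodal mirror $H$, and it misses the second orbit. We divide all intersection numbers by the degree of this cover. At each of the $2a$ points over the nodes, the curve meets one orthogonal mirror with multiplicity $1/m$. At each cusp it meets $h-1$ other mirrors, each with multiplicity $6/(mh)$, the reciprocal of the greatest common divisor of the degrees of $G$. Since $G$ is irreducible, the numbers $\cos^2\theta_{HH'}$ for these mirrors sum to $h/2-1$.

Let $x$ be the degree of $\lam$ on the curve. The sum of the nodal mirrors is $1/m$ times the discriminant, so
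\[
\frac{N^2}m=-x+\frac{2a}m+(h-1)\frac{6b}{mh}.
\]
If $\delta_H\ne0$, then \eqref{eq:ball} gives
\[
nx=-\frac{2a}m+\Big((n+1)\Big(\frac h2-1\Big)-(h-1)\Big)\frac{6b}{mh}.
\]
Eliminating $x$ yields $(n+1)(2a+3b)=nN^2$. This is impossible, since $7\nmid27^2$ and $11\nmid80^2$. So $\delta$ vanishes on the nodal mirrors.

Distinct mirrors in the second orbit are disjoint. For quartics this is \cite[Lem.~4.5]{LooQuartic}. For threefolds, in the sign convention of \cite{ACT2}, $\Lam=\langle r_0\rangle\oplus\Lam_{10}$, where $r_0$ has norm $3$ and $\Lam_{10}=\sqrt{-3}\,\Lam_{10}^*$. Every chordal root is congruent to $\pm r_0$ modulo $\sqrt{-3}\,\Lam$. So the inner product of two of them is a nonzero multiple of $3$, and their mirrors are equal or disjoint. Equation \eqref{eq:ball} on a mirror $H$ of the second orbit now reads $n\delta_H\lam=0$. Thus $\delta=0$, and $M$ is rigid by Theorem~\ref{thm:ball}.

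It remains to show that $\wh\Gam=\Gam$. Let $\vartheta=1+i$ or $\sqrt{-3}$, respectively, and join two roots if their inner product has absolute value $|\vartheta|$. Then $\Lam$ is spanned by a connected set of roots. For quartics take the basis with diagram $E_7$ \cite{Loo}. For threefolds take the $A_{10}$ chain spanning $\Lam_{10}$ \cite[\S2]{ACT2}, together with $r_0+y$, where $y$ generates the radical of the span of the first five roots. A unitary transformation preserving $\calH$ sends each root $r$ in this set to $c_r$ times a root, with $|c_r|=1$. If $r$ and $s$ are joined, then $c_r/c_s$ is a unit, because every integer of absolute value $|\vartheta|$ is a unit multiple of $\vartheta$. So a scalar multiple of the transformation preserves $\Lam$. This completes the proof of Theorem~\ref{thm:hyp}. \qed

\end{document}
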